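\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,esint,geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\Sph}{\mathbb{S}^1}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\vt}{\vartheta}
\newcommand*{\nn}{\mathbf{n}}
\newcommand*{\EE}{\mathcal{E}}
\newcommand*{\TT}{\mathcal{T}}
\newcommand*{\DD}{\mathcal{D}}
\newcommand*{\Err}{\mathrm{Err}}
\newcommand*{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[$C^{1,1}$ regularity and the Morse index]{Planar Semilinear Equations with Bounded Nonlinearity:\\ $C^{1,1}$ Regularity and a Sharp Morse Index Bound}
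\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine when minimality, or a bound on the Morse index, forces the solutions of
\[
\Delta u=f(u)
\]
to have bounded second derivatives. The nonlinearity is only assumed to be bounded and measurable.

First, we show that planar minimizers of $\int\frac12|\nabla u|^2+F(u)$ are of class $C^{1,1}$ for every Lipschitz potential $F$. This is the endpoint case of the theorem of Giaquinta and Giusti on H\"older potentials.

Second, for planar solutions of Morse index $m$ we prove that
\[
\|D^2u\|_{L^\infty(B_{1/2})}\le C(1+m^2)\big(\|u\|_{L^1(B_1)}+\|\Delta u\|_{L^\infty(B_1)}\big),
\]
with an absolute constant $C$. The same estimate holds for the stream function of any steady Euler flow with bounded vorticity.

Finally, we show that the factor $m^2$ is optimal, and that minimizers need not be $C^{1,1}$ in any dimension $n\ge3$, even if $F\in C^1$.
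\end{abstract}

\maketitle

\section{Introduction}

A function with bounded Laplacian has second derivatives in BMO, but in general not in $L^\infty$. For the autonomous equation
\begin{equation}\label{eq:PDE}
\Delta u=f(u),\qquad f\in L^\infty(\R),
\end{equation}
one can hope for more, because the right-hand side is constant on the level sets of $u$. Indeed, Shahgholian \cite{Sh03} proved that solutions are $C^{1,1}$ whenever $f'\ge-C$. Some hypothesis is necessary: in the plane, the equation $\Delta u=-\operatorname{sign}u$ has solutions which behave like $x_1x_2\log(1/|x|)$ at the origin; see \cite{BC94,AW06}.

In this paper we make no structural assumption on $f$, and we ask instead for a variational property of the solution.

\subsection{Motivation: the endpoint of a theorem of Giaquinta and Giusti}

Consider the functional
\begin{equation}\label{eq:J}
\mathcal J(u)=\int_{B_1}\tfrac12|\nabla u|^2+F(u)\,dx,\qquad B_1\subset\R^n .
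\end{equation}
We call $u\in H^1(B_1)$ a \emph{minimizer} if $\mathcal J(u)\le\mathcal J(u+v)$ for all $v\in H^1_0(B_1)$. When $F\in C^{0,\gamma}$ with $\gamma\in(0,1)$, minimizers are locally of class $C^{1,\gamma/(2-\gamma)}$, and this exponent is optimal. This is due to Phillips \cite{Ph83} for the model potential and to Giaquinta and Giusti \cite{GG84} in general. At $\gamma=1$ the exponent equals one, but comparison with harmonic functions loses a logarithm. This leaves the following question:
\begin{equation}\label{eq:question}
\text{\it If $F$ is Lipschitz, are the minimizers of \eqref{eq:J} locally of class $C^{1,1}$?}
\end{equation}
The answer is yes for semiconvex $F$, by \cite{Sh03}. In the plane it is also yes for $F(t)=-t_+$, by a theorem of Monneau and Weiss \cite{MW07}. To our knowledge, the general case has remained open, even for $n=2$. We refer to \cite{Sh16,IMN17} for the wider problem of finding conditions under which \eqref{eq:PDE} implies $C^{1,1}$ regularity.

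\subsection{First main result: planar minimizers}

In two dimensions, the answer to \eqref{eq:question} is always positive.

\begin{theorem}\label{thm:min}
Let $F:\R\to\R$ be Lipschitz and let $u$ be a minimizer of \eqref{eq:J} in $B_1\subset\R^2$. Then
\[
\|D^2u\|_{L^\infty(B_{1/2})}\le C\big(\|u\|_{L^1(B_1)}+\Lip(F)\big),
\]
where $C$ is an absolute constant.
\end{theorem}

\subsection{Second main result: solutions of finite Morse index}

Minimality is only used through the second variation. This quadratic form makes sense away from the critical points of $u$ even if $f$ is merely measurable. It defines an index $\ind(u)$, which for $f\in C^1$ does not exceed the usual Morse index; see Definition~\ref{def:index}.

\begin{theorem}\label{thm:semilinear}
Let $f$ be a bounded Borel function and let $u$ solve \eqref{eq:PDE} in $B_1\subset\R^2$. Then
\begin{equation}\label{eq:main}
\|D^2u\|_{L^\infty(B_{1/2})}\le C\big(1+\ind(u)^2\big)\big(\|u\|_{L^1(B_1)}+\|\Delta u\|_{L^\infty(B_1)}\big),
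\end{equation}
where $C$ is an absolute constant.
\end{theorem}

Thus the Calder\'on--Zygmund inequality holds at $p=\infty$ for stable planar solutions, and every planar solution which is not locally $C^{1,1}$ has infinite index.

\subsection{Third main result: optimality}

Neither the exponent $2$ in \eqref{eq:main} nor the dimension can be improved. In particular, the answer to \eqref{eq:question} is positive exactly when $n\le2$.

\begin{theorem}\label{thm:sharp}
\begin{itemize}
\item[(i)] For every $m\ge1$ there are a Lipschitz function $f$ with $|f|\le1$ and a solution of \eqref{eq:PDE} in $B_1\subset\R^2$, of Morse index at most $m$, such that $|u|\le1$ and $|D^2u(0)|\ge cm^2$. Here $c>0$ is an absolute constant.
\item[(ii)] For every $n\ge3$ there are a concave $F\in C^1(\R)$ with $|F'|\le1$ and a minimizer of \eqref{eq:J} which is not $C^{1,1}$ near the origin.
\end{itemize}
\end{theorem}

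\section{Statement of the results}

\subsection{Steady flows and their index}

The proof does not need $\Delta u$ to be a single-valued function of $u$, so we work in a larger class.

\begin{definition}\label{def:index}
Let $B_1\subset\R^2$. A function $u\in W^{2,2}_{\rm loc}(B_1)$ with $\Delta u\in L^\infty(B_1)$ is a \emph{steady flow} if there is a locally Lipschitz function $\sigma:B_1\to\R$ such that
\begin{equation}\label{eq:steady}
\nabla\sigma=2\,\Delta u\,\nabla u\qquad\text{a.e.}
\end{equation}
Note that $u\in C^1(B_1)$. For Lipschitz $\xi$ with compact support in $\{\nabla u\neq0\}$ we set
\begin{equation}\label{eq:Q}
Q(\xi):=\int|\nabla\xi|^2-\Delta u\,\dv\Big(\xi^2\frac{\nabla u}{|\nabla u|^2}\Big)\,dx .
\end{equation}
The \emph{index} $\ind(u)$ is the supremum of the dimensions of the spaces of such functions on which $Q$ is negative definite.
\end{definition}

Solutions of \eqref{eq:PDE} are steady flows, with $\sigma=2\int_0^uf$. If $f$ is Lipschitz, an integration by parts gives $Q(\xi)=\int|\nabla\xi|^2+f'(u)\xi^2$.

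In general, \eqref{eq:steady} says that $\nabla^\perp u$ is a stationary solution of the incompressible Euler equations with vorticity $\Delta u$. The form $Q$ is then the one which appears in Arnold's stability theorems; see \cite[Chapter II]{AK98}.

\subsection{The Hessian estimate}

Theorem~\ref{thm:semilinear} is a special case of the following result.

\begin{theorem}\label{thm:flow}
Estimate \eqref{eq:main} holds for every steady flow. In particular, a planar steady Euler flow with bounded vorticity and finite index has locally Lipschitz velocity.
\end{theorem}

Let us describe the proof. If $D^2u$ is much larger than $\Delta u$ near a critical point, then at scale $r$ the function $u$ is close to a harmonic saddle of some size $\tau(r)\gg1$. We want to show that the growth of $\tau$ as $r\downarrow0$ creates instability.

To first order in $1/\tau$, the form $Q$ acts on radial functions as a one-dimensional Schr\"odinger operator, with potential $2\,d\log\tau/d\log r$. The second-order terms have size $\tau^{-2}$ at each dyadic scale. They cannot be discarded, because $\tau$ may grow arbitrarily slowly, so that their sum is not controlled.

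The main point is that these terms have a favorable sign. In hodograph coordinates they form a translation-invariant quadratic form on a cylinder. This form is indefinite. However, it is negative on the solutions of a transport equation, which expresses that $\sigma$ is constant along the level curves of $u$. The sign comes from an explicit series, and ultimately from the inequality $\pi^2>8$; see Lemma~\ref{lem:linear}. There is one neutral direction, given by the non-harmonic saddles. We remove it by a scale-dependent $SL_2(\R)$ change of variables.

\subsection{Comparison with earlier results}

\begin{itemize}
\item Shahgholian \cite{Sh03} and Indrei--Minne--Nurbekyan \cite{IMN17} prove $C^{1,1}$ estimates in all dimensions, under a one-sided Lipschitz condition and under Dini-type conditions on $f$, respectively.
\item Monneau--Weiss \cite{MW07} and Chanillo--Kenig--To \cite{CKT08} treat planar minimizers of the unstable obstacle problem and of the composite membrane problem. In both cases $f$ has a single jump. The idea of excluding cross-shaped singularities by the second variation comes from these papers.
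\item Figalli--Franceschini \cite{FF26} prove that $\|D^2u\|_{L^\infty(B_{1/2})}\le C\|u\|_{L^1(B_1)}$ for stable planar solutions when $-f$ is nonnegative, nondecreasing and convex. They first bound $\Delta u$, and then use convexity to bound $D^2u$. Theorem~\ref{thm:semilinear} shows that the second implication holds for every $f$. The term $\|\Delta u\|_{L^\infty}$ cannot be dropped in general, as the stable solutions $\tanh(jx_1)$, $j\to\infty$, show.
\item Singular solutions of the unstable obstacle problem were constructed by Andersson--Weiss \cite{AW06} and analyzed by Andersson--Shahgholian--Weiss \cite{ASW10,ASW12}. We use their method of following a harmonic quadratic projection across scales, and Theorem~\ref{thm:sharp} adapts the fixed point construction of \cite{AW06}.
\end{itemize}

\section{Preliminary estimates}

\subsection{Notation}

We write $A\lesssim B$ or $A=O(B)$ when $|A|\le CB$ for an absolute constant $C$. In Lemma~\ref{lem:proj} the constants may also depend on $n$. We identify $\R^2$ with $\mathbb C$. On the cylinder $\R\times\Sph$, with coordinates $(t,\vt)$, the symbol $\|\cdot\|$ is the $L^2$ norm and $\overline v(t)$ is the average of $v(t,\cdot)$. We denote by $\Pi v(t,\cdot)$ the orthogonal projection of $v(t,\cdot)$ onto the span of $\cos2\vt$ and $\sin2\vt$.

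\subsection{The pressure}

For a steady flow we put
\[
P:=|\nabla u|^2-\sigma .
\]
This is the classical $P$-function \cite{Sp81}, and $-P/2$ is the pressure of the fluid. Where $\nabla u\ne0$ we write $\nabla u=|\nabla u|e^{i\theta}$. Formula \eqref{eq:SZ} below is the identity of Sternberg and Zumbrun \cite{SZ98}.

\begin{lemma}\label{lem:P}
In the open set $\{\nabla u\ne0\}$ we have
\begin{equation}\label{eq:CR}
2|\nabla u|^2\nabla\theta=(\partial_2P,-\partial_1P),\qquad \dv\Big(\frac{\nabla P}{|\nabla u|^2}\Big)=0,
\end{equation}
the functions $P$ and $\theta$ are of class $C^1$, and
\begin{equation}\label{eq:HessP}
|D^2u|\lesssim\frac{|\nabla P|}{|\nabla u|}+|\Delta u|\qquad\text{a.e.}
\end{equation}
Moreover, for every Lipschitz $\eta$ with compact support in this set,
\begin{equation}\label{eq:SZ}
Q(|\nabla u|\eta)=\int|\nabla u|^2\big(|\nabla\eta|^2-\eta^2|\nabla\theta|^2\big)\,dx .
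\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:steady}, $\nabla P=2(D^2u\nabla u-\Delta u\nabla u)$. A symmetric $2\times2$ matrix is controlled by its trace and by its value on one unit vector, so \eqref{eq:HessP} holds. Comparing with $|\nabla u|^2\nabla\theta=u_1\nabla u_2-u_2\nabla u_1$ gives the first identity in \eqref{eq:CR}, and taking the curl gives the second. Since $\nabla u\in C^{1/2}_{\rm loc}$, the Schauder estimates for equations in divergence form show that $P\in C^1$. Hence $\theta\in C^1$, and $\nabla u$ is locally Lipschitz in $\{\nabla u\ne0\}$.

Expanding \eqref{eq:Q}, we find
\[
Q(|\nabla u|\eta)=\int|\nabla u|^2|\nabla\eta|^2+\eta^2\big(|\nabla|\nabla u||^2-(\Delta u)^2\big)+\nabla(\eta^2)\cdot(D^2u\nabla u-\Delta u\nabla u).
\]
For every $W^{2,2}$ function, $\dv(D^2u\nabla u-\Delta u\nabla u)=|D^2u|^2-(\Delta u)^2$ in the sense of distributions. Since $|D^2u|^2=|\nabla|\nabla u||^2+|\nabla u|^2|\nabla\theta|^2$, we obtain \eqref{eq:SZ}.
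\end{proof}

\subsection{Approximation by harmonic quadratic polynomials}

The next lemma is standard; compare \cite{ASW10}.

\begin{lemma}\label{lem:proj}
Let $B_1\subset\R^n$ and assume that
\begin{equation}\label{eq:norm}
\|u\|_{L^1(B_1)}+\|\Delta u\|_{L^\infty(B_1)}\le1 .
\end{equation}
For $0<r\le1/8$ let $u_r(x):=r^{-2}(u(rx)-u(0)-r\nabla u(0)\cdot x)$, and let $H_r$ be the $L^2(\partial B_1)$-projection of $u_r$ onto the harmonic quadratic forms. Then $\|u_r-H_r\|_{C^{1,1/2}(B_2)}\lesssim1$, and for every harmonic quadratic form $p$,
\begin{equation}\label{eq:dH}
r\frac d{dr}\int_{\partial B_1}H_r\,p=\int_{B_1}(\Delta u)(rx)\,p(x)\,dx .
\end{equation}
In particular, the operator norm $\tau(r)$ of $D^2H_r$ satisfies $\tau(1/8)\lesssim1$ and $|r\tau'(r)|\lesssim1$.
\end{lemma}

\begin{proof}
The BMO norm of $D^2u$ in $B_{1/2}$ is bounded. By the John--Nirenberg and Morrey inequalities, $u_r$ is within bounded distance in $C^{1,1/2}(B_2)$ of a polynomial of degree two. Since $u_r(0)=|\nabla u_r(0)|=0$ and $|\Delta u_r|\le1$, the affine part and the Laplacian of this polynomial are bounded. It therefore differs from $H_r$ by a bounded amount. The left-hand side of \eqref{eq:dH} equals $\int_{\partial B_1}(\partial_\nu u_r-2u_r)p$, so \eqref{eq:dH} is Green's formula.
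\end{proof}

\section{A quadratic inequality on the cylinder}

For real functions $s,\varphi,\psi$ on $\R\times\Sph$ we write $g:=\Pi s$ and define
\begin{align*}
\EE_1(s,\varphi)&:=\int\big(\varphi_t-\tfrac14g_\vt\big)^2+(\varphi_\vt-s)^2,\\
\EE_2(s,\psi)&:=\int\big(\psi_t-\tfrac12g\big)^2+\psi_\vt^2+4g\psi+s^2+4s\big(\psi-\psi_t+\tfrac12g\big),\\
\TT s&:=\sin2\vt\,(s_t+2s+g)+\cos2\vt\,s_\vt .
\end{align*}
In Section~\ref{sec:reduced}, $\EE_1$ will be the second-order term in the growth of $\log\tau$, and $\EE_2$ the second-order term in $Q$. The operator $\TT$ will describe transport along the level curves of $u$.

\begin{lemma}\label{lem:linear}
There are absolute constants $c,C,L>0$ with the following property. Let $s$ be Lipschitz and supported in $J\times\Sph$, where $J$ is a compact interval. Then there are smooth $\varphi,\psi$, supported in $(J+[-L,L])\times\Sph$, such that $\|\varphi\|_{H^1}+\|\psi\|_{H^1}\le C\|s\|$ and
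\begin{equation}\label{eq:linear}
2\EE_1(s,\varphi)+\EE_2(s,\psi)\le-c\|s\|^2+C\|\TT s-\overline{\TT s}\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to find $\varphi,\psi\in H^1(\R\times\Sph)$ satisfying the two inequalities. Indeed, outside $J\times\Sph$ the integrand in \eqref{eq:linear} is $2|\nabla\varphi|^2+|\nabla\psi|^2$. Multiplying $\varphi,\psi$ by a cutoff in $t$ which equals one on $J$ and has slope $O(1/L)$ therefore increases the left-hand side by at most $O(\|s\|^2/L)$. We take $L$ large and then mollify.

We expand all functions in the modes $e^{i\omega t+ik\vt}$, with $\omega\ne0$ and $k\in\Z$, and we denote the coefficients of $s$ by $s_k=s_k(\omega)$. Set
\[
K_k:=k^2+\omega^2,\qquad K_k^*:=\max\{1,k^2\}+\omega^2,\qquad\ell:=1+|\omega| .
\]

\step{Step 1: Choice of $\varphi$ and $\psi$.}
For $k\neq\pm2$, the contribution of the mode $(\omega,k)$ to $2\EE_1+\EE_2$ is
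\[
2\omega^2|\varphi_k|^2+2|ik\varphi_k-s_k|^2+K_k|\psi_k|^2+4\re\big((1-i\omega)\psi_k\bar s_k\big)+|s_k|^2 ,
\]
where $\bar s_k$ is the complex conjugate. For $k=\pm2$ it is
\[
2\big|i\omega\varphi_k-\tfrac{ik}4s_k\big|^2+2|ik\varphi_k-s_k|^2+K_k|\psi_k|^2+\re\big((8-5i\omega)\psi_k\bar s_k\big)+\tfrac{13}4|s_k|^2 .
\]
For $k\ne0$ we choose the minimizing $\varphi_k,\psi_k$. For $k=0$ we take $\varphi_0=0$, and we choose the $\psi_0$ which is minimizing after $\frac12|\psi_0|^2$ is added. The resulting functions are real and satisfy $|\varphi_k|+|\psi_k|\lesssim|s_k|/\sqrt{K_k^*}$, which gives the $H^1$ bound. The mode $(\omega,k)$ contributes at most $m_k|s_k|^2$, where
\[
m_0=3-\frac{4(1+\omega^2)}{\omega^2+\frac12},\qquad m_{\pm2}=-\frac{1+\omega^2}{K_2},\qquad m_k=\frac{k^2-\omega^2-4}{K_k}\quad(k\ne0,\pm2).
\]
Let $e_j$ be the coefficients of $\TT s$, and let $R^2:=\sum_{j\ne0}|e_j|^2$. By Plancherel's theorem it remains to prove, uniformly in $\omega$, that
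\begin{equation}\label{eq:goal}
\sum_km_k|s_k|^2\le-c\sum_k|s_k|^2+CR^2 .
\end{equation}

\step{Step 2: The recurrence.}
For $j\ne0$ we have
\[
e_j=\tfrac i2\big[(j-4-i\omega-\delta_{j,4})\,s_{j-2}+(j+4+i\omega+\delta_{j,-4})\,s_{j+2}\big].
\]
The two coefficients in the bracket have moduli $\sqrt{K^*_{j-4}}$ and $\sqrt{K^*_{j+4}}$. Hence the numbers $y_k:=(K^*_{k-2}K^*_{k+2})^{1/2}|s_k|$ satisfy
\begin{equation}\label{eq:rec}
|y_{j+2}-y_{j-2}|\le2\sqrt{K_j}\,|e_j|\qquad(j\ne0).
\end{equation}
These relations link the consecutive elements of each of the five chains
\[
4\Z,\qquad1+4\Z,\qquad3+4\Z,\qquad\{2,6,10,\dots\},\qquad\{-2,-6,-10,\dots\},
\]
which form a partition of $\Z$. We can write $m_k|s_k|^2=w_ky_k^2$, with $w_0=m_0/K_2^2$ and $w_k=W_k$ for $k\ne0$, where
\[
W_k:=\frac{k^2-\omega^2-4}{K_{k-2}K_kK_{k+2}}\qquad(k\in\Z).
\]

\step{Step 3: The sign of the series.}
We claim that, for each chain $\Gamma$,
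\begin{equation}\label{eq:sign}
\sum_{k\in\Gamma}w_k\le-c\,\ell^{-3}.
\end{equation}
Let $\Sigma_i$ be the sum of $1/K_k$ over $k\equiv i\pmod4$. Then $\Sigma_1=\Sigma_3$, and
\[
\Sigma_0=\frac\pi{4\omega}\coth\frac{\pi\omega}4,\qquad\Sigma_2=\frac\pi{4\omega}\tanh\frac{\pi\omega}4 .
\]
Also, $\Sigma_1$, $\Sigma_2$ and $\Sigma_0-\omega^{-2}$ are at least $c/\ell$. We have the partial fraction decomposition
\[
16(1+\omega^2)W_k=\frac{\omega^2+(k-2)}{K_{k-2}}+\frac{\omega^2-(k+2)}{K_{k+2}}-\frac{2\omega^2+4}{K_k}.
\]
The terms $(k-2)/K_{k-2}-(k+2)/K_{k+2}$ telescope along a residue class, so
\begin{equation}\label{eq:series}
8(1+\omega^2)\sum_{k\equiv i}W_k=\omega^2(\Sigma_{i+2}-\Sigma_i)-2\Sigma_i .
\end{equation}
For odd $i$ the right-hand side is $-2\Sigma_1$. For $i=2$ it equals
\[
\Big(\frac{\omega^2}{\sinh^2(\pi\omega/4)}-2\Big)\Sigma_2\le-\Big(2-\frac{16}{\pi^2}\Big)\Sigma_2 ,
\]
and the two chains in this class contribute equally, since $W_{-k}=W_k$. For $i=0$ it is at most $-2\Sigma_0$, and we have to add
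\[
8(1+\omega^2)(w_0-W_0)=\frac{16(1+\omega^2)^2}{\omega^2(\omega^2+\frac12)(4+\omega^2)^2}\le\frac2{\omega^2}.
\]
The result is at most $-2(\Sigma_0-\omega^{-2})$. This proves \eqref{eq:sign} in all cases.

\step{Step 4: Conclusion.}
Fix a chain $\Gamma$, and let $y_*$ be the value of $y_k$ at the element of $\Gamma$ closest to zero. By \eqref{eq:rec} and the Cauchy--Schwarz inequality, $(y_k-y_*)^2\lesssim|k|\sum_{0<|j|\le|k|}K_j|e_j|^2$ for $k\in\Gamma$. Therefore
\[
\sum_{k\in\Gamma}\frac{(y_k-y_*)^2}{(\ell+|k|)^4}\lesssim\sum_{j\ne0}K_j|e_j|^2\sum_{|k|\ge|j|}(\ell+|k|)^{-3}\lesssim R^2 .
\]
We have $|w_k|\lesssim(\ell+|k|)^{-4}$, $|s_k|^2\lesssim(\ell+|k|)^{-4}y_k^2$ and $\sum_k(\ell+|k|)^{-4}\lesssim\ell^{-3}$. Together with \eqref{eq:sign}, this gives
\[
\sum_{k\in\Gamma}w_ky_k^2\le-c\,\ell^{-3}y_*^2+C\ell^{-3/2}y_*R+CR^2,\qquad\sum_{k\in\Gamma}|s_k|^2\lesssim\ell^{-3}y_*^2+R^2 .
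\]
Using Young's inequality and summing over the five chains, we obtain \eqref{eq:goal}.
\end{proof}

\section{Reduction of the second variation to one dimension}\label{sec:reduced}

Throughout this section $u$ is a steady flow satisfying \eqref{eq:norm}, we normalize $\sigma(0)=0$, and $\tau$ is as in Lemma~\ref{lem:proj}. We fix radii $0<r_1<r_2\le1/8$ such that
\begin{equation}\label{eq:hyp}
|\nabla u(0)|\le r_1\qquad\text{and}\qquad\tau\ge1/\eps\ \text{ on }[r_1,r_2].
\end{equation}
On $[r_1,r_2]$, the derivative of $\log(r\tau(r))$ with respect to $\log r$ is $1+O(\eps)$. We set $t_i:=\log(r_i\tau(r_i))$, and we assume that $I:=(t_1+1,t_2-1)$ is nonempty.

\begin{proposition}\label{prop:reduced}
If $\eps$ is below an absolute constant, there is $y\in C^1(I)$ with the following properties.
\begin{itemize}
\item[(i)] If $r\in[r_1,r_2]$ and $t=\log(r\tau(r))\in I$, then $y(t)=\log\tau(r)+O(\eps)$.
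\item[(ii)] Let $\chi$ be Lipschitz and supported in a compact interval $J$ with $J+[-L,L]\subset I$. Then there is a Lipschitz $\xi$, with compact support in $\{r_1<|x|<r_2\}\cap\{\nabla u\ne0\}$, such that
\[
Q(\xi)\le4\pi\int_I\chi^2y'\,dt+C\int_I(\chi')^2\,dt .
\]
\end{itemize}
\end{proposition}

We first introduce suitable coordinates, and then derive three exact identities in them.

\subsection{Hodograph coordinates}

Let $r\in[r_1,r_2]$ and $w(x):=(u(rx)-u(0))/(r^2\tau(r))$. By Lemma~\ref{lem:proj} and \eqref{eq:hyp}, there is a reflection $A$ of $\R^2$ such that
\[
\|\nabla w-Ax\|_{C^{1/2}(B_2)}\lesssim\eps,\qquad|\Delta w|\le\eps .
\]
The function $\sigma_w(x):=\sigma(rx)/(r\tau(r))^2$ vanishes at the origin, and its gradient is $2\Delta w\nabla w=O(\eps)$. Hence $P_w:=|\nabla w|^2-\sigma_w=|x|^2+O(\eps)$ in $B_2$.

In $B_2\setminus B_{1/2}$ we have $\dv(|\nabla w|^{-2}\nabla P_w)=0$ and $\dv(|x|^{-2}\nabla|x|^2)=0$. The two coefficients differ by $O(\eps)$ in $C^{1/2}$. The Schauder estimates therefore give $\nabla P_w=2x+O(\eps)$ on $\partial B_1$.

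In the annulus $\{r_1\le|x|\le r_2\}$ we can thus define
\[
t:=\tfrac12\log P,\qquad a_0:=\frac{|\nabla u|^2}P=1+\frac\sigma P,\qquad Z:=x_1-ix_2,\qquad\log Z=:\rho+i\Theta .
\]
By the estimates above and \eqref{eq:CR}, the map $(\rho,\Theta)\mapsto(t,\theta)$ is $C^1$, its differential is ${\rm Id}+O(\eps)$, and
\begin{equation}\label{eq:tr}
t=\log(r\tau(r))+O(\eps)\quad\text{on }\partial B_r .
\end{equation}
Lifted to the strip $[\log r_1,\log r_2]\times\R$, this map is bi-Lipschitz and commutes with the translation by $2\pi$ of the angle. By \eqref{eq:tr}, it follows that $(t,\theta)$ are $C^1$ coordinates on a subset of the open annulus, with range $I\times\Sph$. In these coordinates,
\begin{equation}\label{eq:a0}
|a_0-1|+|\nabla a_0|\lesssim\eps .
\end{equation}

The first identity in \eqref{eq:CR} says that $dt+ia_0\,d\theta$ is a complex multiple of $dZ$. In particular, the Euclidean metric is conformal to $dt^2+a_0^2d\theta^2$. By conformal invariance, \eqref{eq:SZ} with $\eta=e^{-t}\xi_0$ becomes
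\begin{equation}\label{eq:Q0}
Q(\sqrt{a_0}\,\xi_0)=\int a_0^2(\partial_t\xi_0-\xi_0)^2+(\partial_\theta\xi_0)^2-\xi_0^2\,dt\,d\theta .
\end{equation}

\subsection{Removing the non-harmonic saddles}

For $N\in SL_2(\R)$ we define a new angle $\vt$, and functions $\lambda$, $a$, $S$, by
\[
\nn:=e^{i\vt},\qquad N\nn=\lambda e^{i\theta},\quad\lambda>0,\qquad a:=1+S:=a_0/\lambda^2 .
\]
Let $B=B(t,N)$ be the symmetric traceless matrix such that
\[
2\,\nn\cdot B\nn=h:=\Pi S .
\]
We let $N=N(t)$ solve $N'=NB(t,N)$, with $N={\rm Id}$ at the left endpoint of $I$. The right-hand side is locally Lipschitz in $N$, and the equation preserves $\det N=1$.

The solution stays close to the rotations. To see this, write $N^TN=\sqrt{1+|M|^2}\,{\rm Id}+M$, with $M$ symmetric and traceless and $|M|$ its operator norm. Since $BM+MB$ is a multiple of the identity, $M'=2\sqrt{1+|M|^2}\,B$. As long as $M$ is small, \eqref{eq:a0} gives $S=-\nn\cdot M\nn+O(\eps+|M|^2)$, and hence
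\[
M'=-M+O(\eps+|M|^2).
\]
Thus $N$ exists on all of $I$, and $|M|+|B|\lesssim\eps$.

From now on we use the coordinates $(t,\vt)$, and all integrals are taken with respect to $dt\,d\vt$. Taking the cross product of $N\nn$ with its differential, we find
\[
\lambda^2d\theta=d\vt+b\,dt,\qquad\text{where }b:=\nn\times B\nn=\tfrac14h_\vt,\quad b_\vt=-h .
\]
The derivative in $t$ at fixed $\theta$ is therefore $D:=\partial_t-b\,\partial_\vt$. From $D(N\nn/\lambda)=0$ we get $D\lambda=\frac12h\lambda$. Finally, we define $Y=Y_1+iY_2$ on $I\times\Sph$ by
\[
\log Z=t+i\vt+Y .
\]
The preceding bounds imply
\begin{equation}\label{eq:small}
|S|+|\nabla S|+|h|+|b|+|\nabla Y|\lesssim\eps .
\end{equation}

\subsection{Three exact identities}

\emph{The Cauchy--Riemann equation.} Since $dt+ia(d\vt+b\,dt)=dt+ia_0\,d\theta$ is a multiple of $dZ$,
\begin{equation}\label{eq:Beltrami}
\partial_\vt\log Z=ia\,D\log Z .
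\end{equation}

\smallskip
\emph{The second variation.} We put $\xi_0=\zeta/\lambda$ in \eqref{eq:Q0}. The components of $N\nn$ solve $v_{\vt\vt}+v=0$ and have Wronskian one, so $\lambda_{\vt\vt}+\lambda=\lambda^{-3}$. Hence, for fixed $t$,
\[
\int(\partial_\theta\xi_0)^2-\xi_0^2\,d\theta=\int\zeta_\vt^2+\Big(\frac{\lambda_{\vt\vt}}\lambda-\frac1{\lambda^4}\Big)\zeta^2\,d\vt=\int\zeta_\vt^2-\zeta^2\,d\vt .
\]
With $V:=D\zeta-\frac12h\zeta$, the first term in \eqref{eq:Q0} is $\int a^2(V-\zeta)^2$. Since $b_\vt=-h$, we have $-2\int\zeta V=2\int h\zeta^2$. Therefore, for Lipschitz $\zeta$ with compact support,
\begin{equation}\label{eq:Qgauge}
Q(\sqrt a\,\zeta)=\int V^2+\zeta_\vt^2+2h\zeta^2+(2S+S^2)(\zeta-V)^2 .
\end{equation}

\smallskip
\emph{The transport equation.} Write $N\nn=\alpha e^{i\vt}+\beta e^{-i\vt}$, with complex $\alpha(t),\beta(t)$. Then $|\alpha|=1+O(\eps)$ and $|\beta|\lesssim\eps$. Let $G:=u_1+iu_2=e^t\sqrt a\,N\nn$. The form $du=\re(G\,dZ)$ is closed. By \eqref{eq:Beltrami}, this means that
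\[
\re\big[DZ\,(i\,DG-G_\vt/a)\big]=0\qquad\text{a.e.}
\]
Here
\[
DG=\Big(1+\frac{DS}{2a}+\frac h2\Big)G,\qquad G_\vt=\Big(\frac{S_\vt}{2a}+i\Big)G-2ie^t\sqrt a\,\beta e^{-i\vt}.
\]
Moreover, the argument of $DZ=Z(1-ib+DY)$ is $\vt+\kappa$, where
\[
\kappa:=Y_2+\arg(1-ib+DY).
\]
Thus $G\,DZ$ is a positive multiple of $U:=e^{i\kappa}(\alpha e^{2i\vt}+\beta)$, and we obtain
\begin{equation}\label{eq:transport}
\im U\,(DS+2S+ah)+\re U\,\frac{S_\vt}a+4\im(\beta e^{i\kappa})=0 .
\end{equation}

\subsection{Proof of Proposition~\ref{prop:reduced}}

We take $y:=-\overline{Y_1}=t-\overline\rho$. If $t=\log(r\tau(r))$, then \eqref{eq:tr} shows that $\rho=\log r+O(\eps)$ on $\{t\}\times\Sph$. This proves (i). To prove (ii), set
\[
s:=\chi S,\qquad g:=\Pi s=\chi h,\qquad\DD:=\|s\|+\|\chi'\| .
\]
We write $\Err$ for any quantity of size $O(\eps\DD^2+\|\chi'\|\DD)$.

\step{Step 1: Control of $Y$.}
Let $d(t):=\|S(t,\cdot)\|_{L^2(\Sph)}+\|\nabla Y(t,\cdot)\|_{L^2(\Sph)}$. Then $|B|+|h|+|b|\lesssim\|S(t,\cdot)\|_{L^2(\Sph)}\le d\lesssim\eps$. We claim that
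\begin{equation}\label{eq:d}
\|\chi d\|\lesssim\DD .
\end{equation}
For Lipschitz functions $v(t,\vt)$ and $\eta(t)$, the latter with compact support, integration by parts gives
\begin{equation}\label{eq:jac}
\int\eta\,(\rho_tv_\vt-\rho_\vt v_t)=\int\eta\,(\partial_tY_1\,v_\vt-\partial_\vt Y_1\,v_t)=\int\eta'\,\partial_\vt Y_1\,(v-\overline v).
\end{equation}
For $\eta=\chi^2$ and $v=Y_2$, this is $O(\|\chi'\|\|\chi\nabla Y\|)$ by \eqref{eq:small} and the Poincar\'e inequality on $\Sph$. By \eqref{eq:Beltrami} and \eqref{eq:small}, $|Y_\vt-iY_t|\lesssim|S|+|b|$. Since $|\nabla Y|^2-|Y_\vt-iY_t|^2$ is twice the Jacobian of $Y$, we get
\[
\|\chi\nabla Y\|^2\lesssim\|s\|^2+\|\chi'\|\|\chi\nabla Y\| ,
\]
and \eqref{eq:d} follows.

\step{Step 2: Simplifying the transport equation.}
Define real functions $\gamma,p,q$ of $t$ by
\[
\alpha e^{i\overline{Y_2}}=|\alpha|e^{i\gamma},\qquad\beta e^{i\overline{Y_2}}=|\alpha|(p+iq).
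\]
Then $|p|+|q|\lesssim\eps$ and $|\gamma'|+|p'|+|q'|\lesssim d$. Also, $\|\kappa-\overline{Y_2}\|_{L^2(\Sph)}\lesssim d$ for each $t$. In \eqref{eq:transport} we replace $\kappa$ by $\overline{Y_2}$, $D$ by $\partial_t$ and $a$ by $1$, and we divide by $|\alpha|$. By \eqref{eq:small}, we obtain
\begin{equation}\label{eq:frozen}
\sin(2\vt+\gamma)(S_t+2S+h)+\big(\cos(2\vt+\gamma)+p\big)S_\vt+4q=E,
\end{equation}
with $\|E(t,\cdot)\|_{L^2(\Sph)}\lesssim\eps(d+|q|)$. Averaging \eqref{eq:frozen} in $\vt$ gives
\[
4q=-\frac d{dt}\,\overline{\sin(2\vt+\gamma)S}+O(d+\eps|q|).
\]
We multiply by $\chi^2q$ and integrate by parts in $t$. Since $|q'|\lesssim d\lesssim1$, this yields $\|\chi q\|^2\lesssim\DD^2+\DD\|\chi q\|+\eps\|\chi q\|^2$. Hence
\begin{equation}\label{eq:q}
\|\chi q\|\lesssim\DD .
\end{equation}

\step{Step 3: Straightening the level curves.}
We eliminate $\gamma$ and $p$ by a change of variable $\vt=\Phi(t,\phi)$. We define it by
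\begin{align*}
\Phi+\tfrac12\gamma&=\arcsin\big(\sqrt{1+p}\,\sin\phi\big)&&\text{for }|\phi|\le\tfrac\pi4,\\
\Phi+\tfrac12\gamma&=\arccos\big(\sqrt{1-p}\,\cos\phi\big)&&\text{for }|\phi-\tfrac\pi2|\le\tfrac\pi4,
\end{align*}
and $\Phi(t,\phi+\pi)=\Phi(t,\phi)+\pi$. These definitions match at the endpoints, so $\Phi$ is Lipschitz, and
\begin{equation}\label{eq:Phi}
|\Phi+\tfrac12\gamma-\phi|+|\Phi_\phi-1|\lesssim\eps,\qquad|\Phi_t|\lesssim d .
\end{equation}
By construction $\cos(2\Phi+\gamma)+p=(1\pm p)\cos2\phi$, where $\pm$ is the sign of $\cos2\phi$. Let $\tilde S(t,\phi):=S(t,\Phi(t,\phi))$ and $\nu:=(1\pm p)/\Phi_\phi=1+O(\eps)$. Then
\[
\sin(2\Phi+\gamma)=\nu\sin2\phi,\qquad\big(\cos(2\Phi+\gamma)+p\big)S_\vt=\nu\cos2\phi\,\tilde S_\phi,\qquad S_t=\tilde S_t+O(\eps d).
\]
The operator $\Pi$ is the convolution with a smooth kernel. Hence \eqref{eq:Phi} also gives
\begin{equation}\label{eq:Pi}
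h\circ\Phi=\Pi\tilde S+O(\eps d),\qquad h_\vt\circ\Phi=\partial_\phi\Pi\tilde S+O(\eps d).
\end{equation}
We multiply \eqref{eq:frozen} by $\chi/\nu$ and use \eqref{eq:d} and \eqref{eq:q}. For $\tilde s:=\chi\tilde S$ we get $\|\TT\tilde s+4\chi q\|\lesssim\eps\DD$. As $\chi q$ depends only on $t$,
\[
\|\TT\tilde s-\overline{\TT\tilde s}\|\lesssim\eps\DD .
\]

We apply Lemma~\ref{lem:linear} to $\tilde s$, and we express the two resulting functions in the variables $(t,\vt)$. This gives Lipschitz functions $\varphi,\psi$ with compact support in $I\times\Sph$. By \eqref{eq:Phi} and \eqref{eq:Pi}, the change of variable alters $\EE_1$, $\EE_2$ and $\|s\|^2$ by $O(\eps\DD^2)$. Therefore
\begin{equation}\label{eq:correctors}
\|\varphi\|_{H^1}+\|\psi\|_{H^1}\lesssim\DD,\qquad2\EE_1(s,\varphi)+\EE_2(s,\psi)\le-c\|s\|^2+\Err .
\end{equation}

\step{Step 4: Expansion of the second variation.}
Take $\zeta:=\chi+\psi$ and $\xi:=\sqrt a\,\zeta$. Then $V=\chi'+\psi_t-\frac12g+O(\eps)(|\psi|+|\psi_\vt|)$. Since $\overline h=0$, we have $\int2h\zeta^2=\int4g\psi+\Err$. Moreover,
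\[
(2S+S^2)(\zeta-V)^2=2\chi^2S+s^2+(4+2S)s(\psi-V)+O(\eps)(\psi-V)^2 .
\]
Inserting this in \eqref{eq:Qgauge}, we obtain
\begin{equation}\label{eq:expQ}
Q(\xi)=2\int\chi^2S+\EE_2(s,\psi)+\Err .
\end{equation}

\step{Step 5: Expansion of the growth rate.}
Consider the scalar product on covectors given by $\langle dv,dw\rangle:=a\,Dv\,Dw+v_\vt w_\vt/a$. By \eqref{eq:Beltrami},
\[
\langle d\Theta,dv\rangle=\rho_tv_\vt-\rho_\vt v_t .
\]
We use the inequality $\langle X,X\rangle\ge2\langle X,X'\rangle-\langle X',X'\rangle$ with $X=\chi\,d\vt+d\varphi$ and $X'=\chi\,d\Theta$. Since $\Theta=\vt+Y_2$, it reads
\[
a(D\varphi-\chi b)^2+\frac{(\chi+\varphi_\vt)^2}a\ge\chi^2\rho_t+2\chi\langle d\Theta,d\varphi\rangle-\chi^2\langle d\Theta,dY_2\rangle .
\]
By \eqref{eq:jac}, the integrals of the last two terms are $\Err$. On the left-hand side, $\chi b=\frac14g_\vt$ and
\[
\frac{(\chi+\varphi_\vt)^2}a=\chi^2-\chi^2S+2\chi\varphi_\vt+\frac{(\varphi_\vt-s)^2}a .
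\]
Integrating, we find
\begin{equation}\label{eq:expY}
-2\pi\int_I\chi^2y'\,dt=\int\chi^2(\rho_t-1)\le-\int\chi^2S+\EE_1(s,\varphi)+\Err .
\end{equation}

\step{Step 6: Conclusion.}
We add \eqref{eq:expQ} and twice \eqref{eq:expY}. The terms $\int\chi^2S$ cancel, and \eqref{eq:correctors} gives
\[
Q(\xi)-4\pi\int_I\chi^2y'\,dt\le-c\|s\|^2+C\eps\DD^2+C\|\chi'\|\DD\le C\|\chi'\|^2 ,
\]
provided that $\eps$ is small. This proves (ii).\qed

\section{Proofs of Theorems~\ref{thm:flow} and~\ref{thm:min}}

\subsection{Growth of the Hessian creates instability}

Each increase of $\sqrt\tau$ by a fixed amount produces a negative direction for $Q$.

\begin{lemma}\label{lem:unstable}
The following holds for every sufficiently large absolute constant $\Lambda$. Let $u$ be a steady flow satisfying \eqref{eq:norm}, let $\mu\ge\Lambda$, and let $0<r_1<r_2\le1/8$ be such that $|\nabla u(0)|\le r_1$ and
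\[
\tau(r_1)=(\mu+\Lambda)^2,\qquad\tau(r_2)=\mu^2,\qquad\tau\ge\mu^2\ \text{ on }[r_1,r_2].
\]
Then $Q(\xi)<0$ for some $\xi$ with compact support in $\{r_1<|x|<r_2\}$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop:reduced} with $\eps=\mu^{-2}$. The constants below do not depend on $\Lambda$. Since $|r\tau'|\lesssim1$ and $\tau(r_1)-\tau(r_2)\ge2\Lambda\mu$, we have $t_2-t_1\ge c\Lambda\mu$. Hence, for $\Lambda$ large, $J:=[t_1+L+2,t_2-L-2]$ has length at least $2\mu$. Let
\[
\chi(t):=\min\{1,\mu^{-1}\operatorname{dist}(t,\R\setminus J)\}.
\]
Where $\chi'>0$, the radius $r$ defined by $t=\log(r\tau(r))$ satisfies $\log(r/r_1)\lesssim\mu$. Thus $\tau(r)=(\mu+\Lambda)^2+O(\mu)$, and $y=2\log(\mu+\Lambda)+O(1/\mu)$. In the same way, $y=2\log\mu+O(1/\mu)$ where $\chi'<0$. Therefore
\[
Q(\xi)\le-4\pi\int_I(\chi^2)'y\,dt+\frac C\mu\le-8\pi\log\Big(1+\frac\Lambda\mu\Big)+\frac C\mu\le\frac{C-4\pi\Lambda}\mu<0 .\qedhere
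\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flow}}

Let $m:=\ind(u)<\infty$. We have $D^2u=0$ a.e.\ on $\{\nabla u=0\}$. By \eqref{eq:HessP}, it is therefore enough to bound $|\nabla P|/|\nabla u|$ at each noncritical point of $B_{1/2}$. After a translation, a dilation and a multiplication by a constant, we have to show that
\begin{equation}\label{eq:atzero}
|\nabla P(0)|\lesssim(1+m^2)|\nabla u(0)|
\end{equation}
whenever \eqref{eq:norm} holds, $\ind(u)\le m$ and $\nabla u(0)\ne0$. Set $r_0:=\min\{|\nabla u(0)|,1/8\}$.

\step{Step 1: The scales above $r_0$.}
Let $r_*$ be a maximum point of $\tau$ on $[r_0,1/8]$. Fix $\Lambda$ as in Lemma~\ref{lem:unstable}, with $\Lambda^2>\tau(1/8)$. Let $k$ be the largest integer with $(k\Lambda)^2\le\tau(r_*)$.

If $k\ge1$, then $r_0<1/8$, so $r_0=|\nabla u(0)|$. For $1\le j\le k$ let $R_j$ be the smallest $r\ge r_*$ with $\tau(r)=(j\Lambda)^2$. Then $R_k<\dots<R_1$, and $\tau\ge(j\Lambda)^2$ on $[R_{j+1},R_j]$. Lemma~\ref{lem:unstable} gives $k-1$ functions with disjoint supports on which $Q$ is negative. Hence $k\le m+1$, and
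\[
T:=1+\max_{[r_0,1/8]}\tau\lesssim1+m^2 .
\]

\step{Step 2: The scales below $r_0$.}
Let $r:=\delta r_0/T$, with $\delta\in(0,1/3)$. Since $|r\tau'|\lesssim1$, we have $1+\tau(r)\lesssim T\log(1/\delta)$. By Lemma~\ref{lem:proj},
\[
\|\nabla u(r\,\cdot)-\nabla u(0)\|_{C^{1/2}(B_1)}\lesssim rT\log(1/\delta)\le\delta\log(1/\delta)|\nabla u(0)| .
\]
We fix an absolute $\delta$ for which the left-hand side is at most $\frac12|\nabla u(0)|$. Then the oscillation of $P=|\nabla u|^2-\sigma$ in $B_r$ is $O(rT|\nabla u(0)|)$. After multiplication by $|\nabla u(0)|^2$, the equation for $P$ in \eqref{eq:CR} is uniformly elliptic in $B_r$, and its rescaled coefficient is bounded in $C^{1/2}$. The Schauder estimates give $|\nabla P(0)|\lesssim T|\nabla u(0)|$, which is \eqref{eq:atzero}.\qed

\subsection{Proof of Theorem~\ref{thm:min}}

Comparing $u$ with $u+\delta\xi$ and letting $\delta\to0^\pm$, we get $|\int\nabla u\cdot\nabla\xi|\le\Lip(F)\|\xi\|_{L^1}$ for all $\xi\in C_c^\infty(B_1)$. Thus $|\Delta u|\le\Lip(F)$, and $u\in W^{2,2}_{\rm loc}\cap C^1$.

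Now let $\xi\in C^\infty_c(\{\nabla u\ne0\})$. For small $|\delta|$, set $v:=u+\delta\xi$, $X_\delta:=\nabla v/|\nabla v|^2$ and $j(\delta):=\mathcal J(v)$. Near the support of $\xi$ we have $\nabla v\ne0$, so $F$ is differentiable at $v(x)$ for a.e.\ $x$ there. By dominated convergence,
\[
j'(\delta)=\int\nabla v\cdot\nabla\xi+F'(v)\xi=\int\nabla v\cdot\nabla\xi-F(v)\dv(\xi X_\delta).
\]
Since $j'(0)=0$, we have $\Delta u=F'(u)$ a.e.\ in $\{\nabla u\ne0\}$. Hence $u$ is a steady flow, with $\sigma=2F(u)$.

The last integral can be differentiated at $\delta=0$, again by dominated convergence. Write $\dot X:=\partial_\delta X_\delta|_{\delta=0}$. From $\nabla v\cdot X_\delta=1$ we get $\nabla u\cdot\dot X=-\nabla\xi\cdot X_0$. Therefore
\begin{align*}
0\le j''(0)&=\int|\nabla\xi|^2-F'(u)\,\xi\dv(\xi X_0)-F(u)\dv(\xi\dot X)\\
&=\int|\nabla\xi|^2-F'(u)\dv(\xi^2X_0)=Q(\xi).
\end{align*}
By approximation, $Q\ge0$ on Lipschitz test functions as well. So $\ind(u)=0$, and Theorem~\ref{thm:flow} applies.\qed

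\appendix
\section{The examples}

We prove Theorem~\ref{thm:sharp}. Both parts use the same construction.

\subsection{A family of saddles}

Let $n\in\{2,3\}$ and $p(x):=nx_n^2-|x|^2$. Let $g:[0,\infty)\to[0,1]$ be continuous and nondecreasing, with $g(0)=0$ and $g(2t)\le2g(t)$. We set $f(t):=-\operatorname{sign}(t)g(|t|)$, and we let $A$ be a large absolute constant.

Consider the continuous functions $v$ on $\overline{B_1}$ which are invariant under $O(n-1)\times O(1)$. For such $v$, let $w$ solve $\Delta w=f(v)$ in $B_1$ with $w=0$ on $\partial B_1$. The map $v\mapsto Ap+w-w(0)$ is continuous and has precompact range. By Schauder's theorem it has a fixed point $u$. Then $\Delta u=f(u)$, $u(0)=0$ and $\nabla u(0)=0$.

We apply Lemma~\ref{lem:proj} to a fixed multiple of $w$. By symmetry, the projections are multiples of $p$. We obtain a function $\tau$ on $(0,1/8]$ with $\tau(1/8)\ge A-C$ and
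\begin{equation}\label{eq:ex}
\|r^{-2}u(r\,\cdot)-\tau(r)p\|_{C^1(B_2)}\le C,\qquad r\tau'(r)\int_{\partial B_1}p^2=\int_{B_1}f(u(rx))\,p(x)\,dx ,
\end{equation}
where $C$ does not depend on $A$.

Suppose that $\tau(r)\ge A/2$. The last integrand is nonpositive where $|p|>C/\tau$. It is at most $-cg(\tau r^2)$ where $|p|\ge1/2$, and at most $Cg(\tau r^2)/\tau$ where $|p|\le C/\tau$. For $A$ large, a continuity argument starting from $r=1/8$ now gives
\begin{equation}\label{eq:exgrowth}
\tau(r)\ge A/2\qquad\text{and}\qquad-r\tau'(r)\ge c\,g(r^2)\qquad\text{for all }r\le1/8 .
\end{equation}

We cover $B_{1/16}\setminus\{0\}$ by non-overlapping dyadic cubes $\mathcal K$, whose side is comparable to a small fixed multiple of the distance $r$ from the center of $\mathcal K$ to the origin. By \eqref{eq:ex}, for each $\mathcal K$ there is $i$ such that $|\partial_iu|\ge c\tau(r)r$ in $\mathcal K$. Let $\Gamma$ be a segment crossing $\mathcal K$ in the direction $e_i$. For all $z\in\R$, $\delta>0$ and Lipschitz $v$,
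\begin{equation}\label{eq:segment}
\mathcal H^1\big(\Gamma\cap\{|u-z|<\delta\}\big)\le\frac{C\delta}{\tau(r)r},\qquad\sup_\Gamma v^2\le Cr\int_\Gamma|\nabla v|^2+\frac{v^2}{|x|^2} .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:sharp}(i)}

For bounded $m$ a harmonic quadratic polynomial suffices, so let $m$ be large. Take $n=2$ and $g(t)=\min\{e^{2T}t,1\}$, with $T$ large. Then $u\in C^2$. Writing $r=e^{-s}$, \eqref{eq:exgrowth} gives $\tau(r)\ge c(A+\min\{s,T\})$. In particular, $|D^2u(0)|\ge cT$.

The potential $-f'(u)$ equals $e^{2T}$ on $\{|u|<e^{-2T}\}$ and vanishes a.e.\ elsewhere. On each cube we use either \eqref{eq:segment} or the bound $-f'\le e^{2T}$. For $\xi$ supported in $B_{1/16}$ we get
\[
\int|\nabla\xi|^2+f'(u)\xi^2\ge\int\tfrac12|\nabla\xi|^2-\mathcal V\Big(\log\frac1{|x|}\Big)\frac{\xi^2}{|x|^2},
\]
where
\[
\mathcal V(s):=C\min\Big\{\frac1{A+\min\{s,T\}},\,e^{2(T-s)}\Big\}.
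\]
For $A$ large we have $\mathcal V\le\frac12$, so the nonradial Fourier modes of $\xi$ give a nonnegative contribution. The radial mode gives a positive multiple of $\int_0^\infty\frac12(\xi')^2-\mathcal V\xi^2\,ds$.

Let $s_j:=\eta j^2$, with $\eta>0$ a small absolute constant, and let $k$ be the first index with $s_k\ge2T$. For $j<k$ we have $(s_{j+1}-s_j)^2\sup_{[s_j,s_{j+1}]}\mathcal V\le C\eta\le\frac12$. Also, $\int_{s_k}^\infty(s-s_k)\mathcal V\,ds\le\frac12$. Hence the radial form is nonnegative on the functions which vanish at $s_0,\dots,s_k$. The Morse index of $u$ in $B_{1/16}$ is therefore at most $k+1\le C\sqrt T$.

We choose $T=(m/C)^2$, rescale $B_{1/16}$ to $B_1$, and divide $u$ by an absolute constant.\qed

\subsection{Proof of Theorem~\ref{thm:sharp}(ii)}

Take $n=3$, $g(t)=1/\log(e+1/t)$ and $F(t):=\int_0^tf$. Then $F\in C^1$ is concave and $|F'|\le1$. By \eqref{eq:exgrowth}, $\tau(r)\to\infty$ as $r\downarrow0$, so $u$ is not $C^{1,1}$ near the origin.

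We check that $u$ is a minimizer in $B_{1/16}$. The measure $|df|$ has mass $2$. For $v\in C_c^\infty(B_{1/16})$, Taylor's formula gives
\[
F(u+v)-F(u)-f(u)v\ge-\int_\R\big(|v|-|u-z|\big)_+\,|df|(z).
\]
We apply \eqref{eq:segment} with $\delta=\sup_\Gamma|v|$, sum over the cubes, and use Hardy's inequality in $\R^3$. For every $z$ we obtain
\[
\int\big(|v|-|u-z|\big)_+\,dx\le\frac CA\int|\nabla v|^2+\frac{v^2}{|x|^2}\,dx\le\frac CA\int|\nabla v|^2\,dx .
\]
Since $\Delta u=f(u)$, it follows that $\mathcal J(u+v)-\mathcal J(u)\ge(\frac12-C/A)\int|\nabla v|^2\ge0$ for $A$ large. By density, $16^2u(\cdot/16)$ is a minimizer in $B_1$. For $n>3$ we extend this function independently of the remaining variables. It is still a minimizer, by Fubini's theorem.\qed

\end{document}
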